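\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\newcommand{\tr}[1]{\xrightarrow{#1}}

\title{On the time complexity of the simulation preorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
One state of a transition system \emph{simulates} another if it can keep matching the moves of the other.
On systems of size $m$ this is decidable in time $O(m^2)$.
Whether the exponent can be lowered has been open, with a negative answer known only under the Strong Exponential Time Hypothesis.
We settle the question for deterministic algorithms without any hypothesis: on a word RAM, every such algorithm needs $m^2/(\log m)^{O(1)}$ steps.
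The same method shows that, for every $k\ge2$, the product construction is optimal up to polylogarithmic factors for testing whether $k$ tree automata accept a common tree.
\end{abstract}

\noindent\textbf{Keywords:} simulation preorder, unconditional lower bounds, random access machines, tree automata

\section{Introduction}
\label{sec:intro}

A \emph{labelled transition system} consists of finitely many states and of transitions $s\tr{a}s'$, where $a$ is an action.
Its \emph{size} is the number of states plus the number of transitions.
A relation $\mathcal R$ on the states is a \emph{simulation} if, whenever $(s,t)\in\mathcal R$ and $s\tr{a}s'$, there is a transition $t\tr{a}t'$ with $(s',t')\in\mathcal R$.
We write $s\preceq t$ if some simulation contains $(s,t)$.
The \emph{simulation problem} is to decide, given a system and two of its states, whether $s\preceq t$.

Simulation goes back to Milner~\cite{Mil71}, and it is a standard way of proving that an implementation refines a specification.
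In 1995, Henzinger, Henzinger and Kopke~\cite{HHK95} and Bloom and Paige~\cite{BP95} gave algorithms that run in time $O(m^2)$ on systems of size $m$ over a fixed set of actions.
The symmetric variant, bisimilarity, can be decided in time $O(m\log m)$~\cite{PT87}.
This raises the question whether simulation can be decided in time $O(m^{2-\varepsilon})$ for some $\varepsilon>0$.
Groote and Martens showed that it cannot, provided that the Strong Exponential Time Hypothesis (SETH) holds~\cite{GM24}.
That hypothesis implies $\mathrm P\ne\mathrm{NP}$.
To our knowledge, no superlinear lower bound for general algorithms was known without an assumption.

In this paper we prove the quadratic lower bound outright.
For every deterministic word RAM that decides the simulation problem there is a constant $c$ such that, for all large $m$, the machine takes at least
\[
m^2/(\log m)^c
\]
steps on some input of size at most $m$ (Corollary~\ref{cor:main}).
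The bound holds already for two actions and bounded out-degree.
No restriction is placed on how the algorithm works.

Three observations make up the proof.
\begin{itemize}\itemsep=0pt
\item
A computation of $T$ steps on a RAM can be described by Horn rules over facts $q(x)$, where the address $x$ has only $\log T+O(\log\log T)$ bits.
Each rule tests some bits of $x$ individually and flips a fixed set of bits.
\item
Such a rule acts on the two halves of $x$ independently.
Each half can therefore be stored in its own transition system, of size about $\sqrt T$, and derivability becomes failure of simulation.
\item
A truly subquadratic algorithm would then predict the outcome of $T$ steps in fewer than $T$ steps, which diagonalisation forbids.
\end{itemize}
This plan is adapted from the work of Kopczy\'nski and Tan on first-order spectra~\cite{KT15}.
Nothing in it is special to halves.
Cutting the address into $k$ pieces shows that intersection non-emptiness for $k$ tree automata needs time $m^k/(\log m)^{O(1)}$, against the classical upper bound $O(m^k)$ (Corollary~\ref{cor:tree}).

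Section~\ref{sec:related} reviews earlier work and the ideas that we borrow.
Section~\ref{sec:encoding} gives the encoding, first for computations that read each stored value at most once, and then for arbitrary RAMs.
Section~\ref{sec:lower} derives the lower bound for simulation, and Section~\ref{sec:translate} carries it over to tree automata and the $\mu$-calculus.
Section~\ref{sec:conclusion} lists what remains open.

\section{Related works}
\label{sec:related}

Many simulation algorithms have appeared since 1995, for instance those of Ranzato and Tapparo~\cite{RT10} and C\'ec\'e~\cite{Cec17}.
They save time and space when there are few classes of mutually similar states, but they remain quadratic in the worst case.
Our result shows that this is unavoidable, up to polylogarithmic factors.

Unconditional polynomial lower bounds have been derived from the time hierarchy theorem~\cite{HS65,CR73} for several problems with a parameter $k$.
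Adachi, Iwata and Kasai did so for pebble games~\cite{AIK84}.
Berkholz proved that $k$-consistency cannot be decided in time $O(m^{(k-3)/12})$ on a Turing machine~\cite{Ber13}.
Swernofsky and Wehar obtained a bound $m^{\Omega(k)}$ for the intersection of $k$ tree automata~\cite{SW15}.
A recent preprint proves a bound $m^{\Omega(k)}$ for Weisfeiler--Leman equivalence in large dimension $k$, also on word RAMs~\cite{OAI26}.
In these results the exponent is determined only up to a constant factor.
A quadratic lower bound cannot afford to lose even a factor of two.

Such a factor is present in the usual encodings of computations.
Kopczy\'nski and Tan~\cite{KT15} write the address of a point of a computation as a tuple of small numbers.
They reach neighbouring points by shift operators that change the tuple piece by piece, and they then apply a time hierarchy theorem.
We keep these three ingredients, with transition systems in the place of variables.
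Their addresses, however, name both a time and a tape cell, so that time $N^k$ costs $2k+1$ variables.
The simulation of deterministic time by alternating space~\cite{CKS81} likewise uses addresses of $2\log T$ bits.
Half of such an address has $T$ possible values, and the resulting bound for simulation is only linear.

For Turing machines the second coordinate can be saved by oblivious simulation~\cite{PF79}.
For RAMs the closest work is that of Heath, Kolesnikov and Ostrovsky~\cite{HKO23} and of Heath~\cite{Hea24}.
They show that circuits whose order of evaluation depends on the data, such as cyclic circuits, simulate RAMs with polylogarithmic overhead.
From this line of work we take the idea of making memory single-use and routing requests online through a permutation network.
A small circuit does not by itself give our result, because a circuit that is written out gate by gate is an input of size at least $T$.
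We need wiring so regular that the name of a gate can be cut into independent pieces, and Section~\ref{sec:encoding} provides it.

We also use three classical devices: path copying in trees~\cite{ST86}, collision-free packing on the hypercube~\cite{Lei92}, and the division of a work tape among several automata~\cite{Koz77,KLV03}.
All that we need about them is proved below.

\section{An easier encoding, and the general one}
\label{sec:encoding}

We identify $\{0,1\}^d$ with the integers $0,\dots,2^d-1$, and write $\oplus$ for bitwise exclusive or.
A \emph{subcube} is a subset of $\{0,1\}^d$ obtained by fixing some of the bits.
Logarithms are to base two.

A \emph{cube program} $\Pi$ of \emph{dimension} $d$ has a finite set of \emph{labels}.
A \emph{fact} is an expression $q(x)$, where $q$ is a label and $x\in\{0,1\}^d$.
The program has finitely many \emph{rules}
\[
q(x)\ \leftarrow\ q'(x\oplus\delta)\wedge q''(x\oplus\delta)\qquad\text{for all }x\in\Gamma,
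\]
where $\delta\in\{0,1\}^d$ and $\Gamma$ is a subcube.
We call $q$ the \emph{head} and $q',q''$ the \emph{premises}.
There may also be \emph{axioms} $q(a)$, which we regard as rules with no premises, with $\Gamma=\{a\}$ and $\delta=0$.
The \emph{derivable} facts form the least set closed under the rules.
One fact is marked as the \emph{goal}, and $\Pi$ \emph{succeeds} if the goal is derivable.
We write $|\Pi|$ for the length of the description of $\Pi$, so $|\Pi|\ge d$.

We first encode a restricted kind of computation.
Let $T=2^{d-1}$.
Take a word $\sigma_0$ of length $\ell\ge d$ and a Boolean circuit $C$ that maps two words of length $\ell$ to one.
Put $\sigma_x=0^\ell$ for $T\le x<2T$.
For $t=0,\dots,T-2$, let the \emph{target} $\pi_t$ be the number written in the first $d$ bits of $\sigma_t$, and let
\[
\sigma_{t+1}=C(\sigma_t,\sigma_{\pi_t}).
\]
We call $(d,\sigma_0,C)$ a \emph{read-once computation} if the targets are pairwise distinct and each satisfies $\pi_t\le t$ or $\pi_t\ge T$.
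It \emph{accepts} if the last bit of $\sigma_{T-1}$ is $1$.

\begin{proposition}
\label{prop:readonce}
From a read-once computation $(d,\sigma_0,C)$ one can compute in polynomial time a cube program of dimension $d$ that succeeds if and only if the computation accepts.
\end{proposition}

\begin{proof}
We pass through an intermediate model.
A \emph{network} has a node for each $x\in\{0,1\}^d$.
All nodes have the same finite list of registers, which hold words of a common length.
A distinguished register $O$ holds the zero word at every node, and the other registers are initially empty.

An \emph{instruction} is a tuple $(P,Q,g,R,\delta)$, where $P,Q,R$ are registers, $\delta\in\{0,1\}^d$, and $g$ is a circuit that outputs a flag and a word.
Whenever words $a$ and $b$ have been written to $P$ and $Q$ at node $x$, and $g(x,a,b)=(1,v)$, the instruction writes $v$ to $R$ at node $x\oplus\delta$.
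The writes of the network are those obtained by applying instructions in this way as long as possible.
The network is \emph{write-once} if no register of any node receives two different words.

We proceed in two stages.
\begin{itemize}\itemsep=0pt
\item
We build a write-once network of polynomial description that writes $\sigma_t$ at node $t$, for all $t<T$.
The difficulty is to bring $\sigma_{\pi_t}$ to node $t$ without using any register twice.
\item
We replace the network by rules that derive the contents of its registers bit by bit.
\end{itemize}

\medskip\noindent\textbf{Choosing the routes.}
Call each $t\in\{0,\dots,T-2\}$ a \emph{request}.
For $0\le j\le d$, let $u_j(t)$ be the number formed by the $j$ leading bits of $\pi_t$, and put
\[
r_j(t)=|\{t'<t : u_j(t')=u_j(t)\}|,
\qquad
x_j(t)=2^{d-j}u_j(t)+r_j(t).
\]
Since the targets are distinct, $r_j(t)<2^{d-j}$.
Hence $x_j(t)$ is a node whose $j$ leading bits form $u_j(t)$, and $t\mapsto x_j(t)$ is injective.
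Requests with the same value of $u_j$ occupy consecutive nodes in order of time.
Note that $x_0(t)=t$ and $x_d(t)=\pi_t$.

For $j<d$, let $c_j(t)$ be the next bit of the target, so that $u_{j+1}(t)=2u_j(t)+c_j(t)$.
For $0\le i\le d$, let $y_{j,i}(t)$ be the node that takes its $i$ trailing bits from $x_{j+1}(t)$ and its other bits from $x_j(t)$.
The nodes $y_{j,0}(t),\dots,y_{j,d}(t)$ lead from $x_j(t)$ to $x_{j+1}(t)$, and each step changes at most one bit.

\begin{claim}
If $c_j(t)=c_j(t')$ and $y_{j,i}(t)=y_{j,i}(t')$, then $t=t'$.
\end{claim}

Indeed, both $x_j(t)$ and $x_{j+1}(t)$ begin with $u_j(t)$, hence so does $y_{j,i}(t)$.
Thus $u_j(t)=u_j(t')$, and then $u_{j+1}(t)=u_{j+1}(t')$.
Suppose that $t<t'$.
The difference $x_j(t')-x_j(t)$ counts the requests in the interval $[t,t')$ that have this value of $u_j$.
The difference $x_{j+1}(t')-x_{j+1}(t)$ counts those that have this value of $u_{j+1}$, and $t$ is one of them.
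Therefore
\[
0<x_{j+1}(t')-x_{j+1}(t)\le x_j(t')-x_j(t)<2^i,
\]
where the last inequality holds because $x_j(t)$ and $x_j(t')$ agree outside their $i$ trailing bits.
But $x_{j+1}(t)$ and $x_{j+1}(t')$ agree in their $i$ trailing bits, so their difference is a multiple of $2^i$.
This contradiction proves the claim.

\medskip\noindent\textbf{Building the network.}
Let $\mu_j(t)=(\pi_t,x_0(t),\dots,x_j(t))$ and $\nu(t)=(\mu_d(t),\sigma_{\pi_t})$.
The following table lists the registers and their \emph{intended} words.
In it, $t$ ranges over all requests, and $j<d$ in the rows for $K$, $F$ and $B$.
\[
\begin{array}{l|l|l}
\text{register}&\text{node}&\text{intended word}\\ \hline
S&\text{any }x&\sigma_x\\
A_j&x_j(t)&\mu_j(t)\\
K_j&\text{any multiple of }2^{d-j}&(0,0)\\
K_j&x_j(t)+1,\text{ if not a multiple of }2^{d-j}&(n_0,n_1)\\
F_{j,c,i}&y_{j,i}(t),\text{ if }c=c_j(t)&\mu_{j+1}(t)\\
B_{j,c,i}&y_{j,i}(t),\text{ if }c=c_j(t)&\nu(t)\\
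E_j&x_j(t)&\nu(t)
\end{array}
\]
Here $n_c$ is the number of requests $t'\le t$ with $u_{j+1}(t')=2u_j(t)+c$.
All words are padded to a common length $O(d^2+\ell)$.
By the claim and the injectivity of $x_j$, each register of each node has at most one intended word.

Consider the register $K_j$ at node $x_j(t)$.
If $r_j(t)=0$, its intended word is $(0,0)$.
Otherwise $x_j(t)-1=x_j(t'')$, where $t''$ is the last request before $t$ with the same value of $u_j$.
In both cases the word counts the requests \emph{before} $t$ that have this value of $u_j$, separated according to their next bit.
In particular,
\begin{equation}
\label{eq:rank}
\text{component $c_j(t)$ of the intended word of $K_j$ at $x_j(t)$ equals $r_{j+1}(t)$.}
\end{equation}

The nodes act as follows.
\begin{enumerate}\itemsep=0pt
\item
Node $0$ writes $\sigma_0$ to $S$.
Each node $x\ge T$ writes $0^\ell$ to $S$.
Each multiple of $2^{d-j}$ writes $(0,0)$ to $K_j$.
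\item
A node $t\le T-2$ whose register $S$ is full extracts $\pi_t$ and writes $(\pi_t,t)$ to $A_0$.
\item
Let $j<d$, and let $x$ be a node that holds $\mu_j(t)$ in $A_j$ and a pair in $K_j$.
It reads $c=c_j(t)$ from $\pi_t$, computes $x_{j+1}(t)$ by~\eqref{eq:rank}, and writes $\mu_{j+1}(t)$ to $F_{j,c,0}$.
Unless $x+1$ is a multiple of $2^{d-j}$, it also adds one to component $c$ of the pair and writes the result to $K_j$ at node $x+1$.
\item
For $i<d$, a word in $F_{j,c,i}$ is copied to $F_{j,c,i+1}$ at node $y_{j,i+1}(t)$.
A word in $F_{j,c,d}$ is copied to $A_{j+1}$ at the same node.
\item
A node whose registers $A_d$ and $S$ are full writes the pair of their contents to $E_d$.
\item
A word $\nu(t)$ in $E_{j+1}$ is copied to $B_{j,c,d}$ at the same node, where $c=c_j(t)$.
For $i<d$, a word in $B_{j,c,i+1}$ is copied to $B_{j,c,i}$ at node $y_{j,i}(t)$.
A word in $B_{j,c,0}$ is copied to $E_j$ at the same node.
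\item
A node $t$ that holds $\sigma_t$ in $S$ and $\nu(t)$ in $E_0$ writes $C(\sigma_t,\sigma_{\pi_t})$ to $S$ at node $t+1$.
\end{enumerate}

These actions can be expressed by polynomially many instructions with circuits of polynomial size.
An action that reads fewer than two registers uses $O$ for the missing ones.
In items 4 and 6 the destination is $x$ or $x\oplus2^i$, and the word being copied determines which.
We use one instruction for each possibility and let the flags choose.
A write to $x+1$ is split into $d$ instructions: if $x$ ends in a zero followed by exactly $i$ ones, then $x+1=x\oplus(2^{i+1}-1)$.

Each of the items, applied to intended words, produces the intended word of its destination.
By induction on the number of writes, only intended words are ever written.
Hence the network is write-once.

Conversely, all intended words are written.
Suppose that $\sigma_0,\dots,\sigma_t$ and all words belonging to requests before $t$ have been written.
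Then $K_j$ is full at $x_j(t)$ for every $j<d$, so items 2--4 carry the request $t$ to node $\pi_t$.
There $S$ is full, since $\pi_t\le t$ or $\pi_t\ge T$.
Items 5 and 6 carry the answer back, and item 7 writes $\sigma_{t+1}$.
By induction on $t$, node $T-1$ receives $\sigma_{T-1}$.

\medskip\noindent\textbf{Replacing the network by rules.}
We may assume that all inner gates of the circuits have two inputs.
For each register $R$, position $i$ and bit $v$, introduce a label $[R,i,v]$.
For each instruction $\iota=(P,Q,g,R,\delta)$, introduce a label $[\iota]$, and labels $[\iota,\gamma,v]$ for the gates $\gamma$ of $g$.
At node $x$, these labels have the following meanings.
\begin{itemize}\itemsep=0pt
\item $[R,i,v]$: the register $R$ is eventually full, and its bit $i$ is $v$.
\item $[\iota]$: the registers $P$ and $Q$ are eventually full.
\item $[\iota,\gamma,v]$: the registers $P$ and $Q$ are eventually full, and the gate $\gamma$ takes the value $v$ on $x$ and their contents.
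\end{itemize}
These meanings are unambiguous because the network is write-once.

We add a label $\top$, the axiom $\top(0)$, and the rules $\top(x)\leftarrow\top(x\oplus2^i)\wedge\top(x\oplus2^i)$ for $i<d$.
They derive $\top$ everywhere.
The next rules all have mask $0$, so we omit the argument $x$.
They are taken for all bits $v,v'$ and, unless stated otherwise, on the whole cube.
\[
\begin{array}{rcll}
{[O,i,0]}&\leftarrow&\top\wedge\top,\\
{[\iota]}&\leftarrow&[P,1,v]\wedge[Q,1,v'],\\
{[\iota,\gamma,v]}&\leftarrow&[\iota]\wedge[P,i,v]&\text{if $\gamma$ reads bit $i$ of $P$, and likewise for $Q$,}\\
{[\iota,\gamma,v]}&\leftarrow&[\iota]\wedge[\iota]&\text{on the subcube where bit $i$ is $v$, if $\gamma$ reads bit $i$ of $x$,}\\
{[\iota,\gamma,v\circ v']}&\leftarrow&[\iota,\gamma',v]\wedge[\iota,\gamma'',v']&\text{if $\gamma$ applies the operation $\circ$ to $\gamma'$ and $\gamma''$.}
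\end{array}
\]
Finally, let $\gamma_0$ be the flag of $g$, and let $\gamma_i$ be bit $i$ of its output word.
We add
\[
[R,i,v](x)\ \leftarrow\ [\iota,\gamma_0,1](x\oplus\delta)\wedge[\iota,\gamma_i,v](x\oplus\delta).
\]
Every rule preserves the stated meanings, so every derivable fact is true.
By induction on the number of writes, and on the depth of a gate within a circuit, every true fact is derivable.
We take $[S,\ell,1](T-1)$ as the goal.
\end{proof}

We now turn to general machines.
A \emph{RAM} with \emph{word length} $w$ has finitely many registers and $2^w$ memory cells, each holding $w$ bits.
Its \emph{program} is a finite list of instructions.
An instruction loads or stores a cell whose address is in a register, jumps conditionally, accepts, rejects, or assigns to a register a function of other registers.
We allow any function computable in time polynomial in $w$, and a clocked Turing machine for it is part of the program text.
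This covers the usual arithmetic, Boolean and shift operations.
Every instruction takes one step, and all machines are deterministic.

\begin{theorem}
\label{theo:encoding}
There is an algorithm that, given a program $p$, integers $w\ge n\ge2$ and initial contents of the registers, computes a cube program with the following property.
It succeeds if and only if $p$, started with word length $w$ on these registers and zero memory, accepts within $2^n$ steps.
For fixed $p$, the algorithm runs in time $w^{O(1)}$, and the dimension is $n+O(\log w)$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:readonce}, it is enough to construct a read-once computation.

We represent the memory by a binary tree of depth $w$ whose leaves are the cells.
An inner vertex consists of two pointers, and a leaf consists of one word.
A pointer may be null, which stands for a subtree in which all cells are zero.
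Initially the pointer to the root is null.

The word $\sigma_t$ begins with $\pi_t$ and ends with an acceptance bit.
In between it has the following fields:
\begin{itemize}\itemsep=0pt
\item
the time $t$, the program counter, the registers, and the number of instructions executed;
\item
the pointer to the root, a scratch area for $w+1$ vertices, and a counter for the position within the current round;
\item
a \emph{vertex field}, which holds one vertex of the tree.
\end{itemize}
A non-null pointer is a time $t'$, and it refers to the vertex field of $\sigma_{t'}$.

One instruction of $p$ is executed in a round of $O(w)$ steps.
Let $a$ be the address that it uses, with $a=0$ if it uses none.
First we walk from the root to the leaf $a$, fetching one vertex per step into the scratch area.
Behind a null pointer there is nothing to fetch, and we record two null pointers or a zero leaf.
Then we execute the instruction.
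Finally we put new copies of the $w+1$ vertices into the vertex field, one per step, from the leaf upwards.
The new leaf holds the possibly changed word.
Each new inner vertex points to the copy made just before it, and keeps its old pointer to the other child.
The last copy becomes the root.

In each step that fetches nothing we set $\pi_t=T+t$.
When $p$ halts, or when $2^n$ rounds are over, we set the acceptance bit accordingly and fetch nothing more.
There are $O(w2^n)$ steps before that point, so some $d=n+O(\log w)$ makes $T=2^{d-1}$ large enough.
The word $\sigma_{t+1}$ is computed from $\sigma_t$ and $\sigma_{\pi_t}$ in time $w^{O(1)}$.
The standard translation of Turing machines into circuits therefore yields $C$ in time $w^{O(1)}$.

It remains to check the targets.
Those of the form $T+t$ are distinct.
Every other target is a vertex of the current tree, and so is at most $t$.
Within a round no vertex is fetched twice.
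A vertex fetched in a round is absent from the tree at the end of that round.
It never returns, because each tree consists of new vertices and of vertices of the preceding tree.
Hence all targets are distinct.
\end{proof}

\section{A quadratic lower bound}
\label{sec:lower}

When a RAM is used to decide a problem, an input of size $m$ is stored in the first $O(m)$ cells and the rest of the memory is zero.
The word length is $\lceil c_0\log m\rceil$, for a constant $c_0$ that is chosen together with the program.

A RAM with word length $W$ can emulate a fixed number of RAMs with word lengths at most $W/2$, at constant slowdown.
It interleaves their memories, and passes the shorter word length to their operations as an extra argument.

The next theorem is the diagonal argument behind the time hierarchy theorem, in the form that we need.

\begin{theorem}
\label{theo:diagonal}
Let $X$ be a decision problem and let $k>1$.
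Suppose that a RAM with word length $O(d+\log|\Pi|)$ transforms each cube program $\Pi$ of dimension $d$, in time $2^{d/k}|\Pi|^{O(1)}$, into an instance of $X$.
Suppose also that this instance is positive exactly when $\Pi$ succeeds, or else that it is positive exactly when $\Pi$ fails.

Then for every RAM $M$ that decides $X$ there is a constant $c$ such that, for all large $m$, the machine $M$ takes at least $m^k/(\log m)^c$ steps on some input of size at most $m$.
\end{theorem}

\begin{proof}
For a program $p$ and an integer $n$ with $n^2\ge|p|$, let $\Pi(p,n)$ be the cube program given by Theorem~\ref{theo:encoding} for $w=n^2$, where the first two registers initially hold the text of $p$ and the number $n$.

Let $D$ be the following program, which expects $p$ and $n$ in its first two registers.
It computes $\Pi(p,n)$, transforms it into an instance of $X$, and emulates $M$ on that instance.
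It rejects if the answer shows that $\Pi(p,n)$ succeeds, and accepts otherwise.

Run $D$ with word length $n^2$, taking for $p$ the text of $D$ itself.
This text is fixed, so $\Pi(D,n)$ has dimension $n+O(\log n)$ and description length $n^{O(1)}$.
There is thus a constant $c_1$ such that, for large $n$, the resulting instance $I_n$ has size at most $2^{n/k}n^{c_1}$ and is produced within that many steps.
The emulated machines have word length $O(n)$, so the emulation is correct for large $n$.

If this run halted within $2^n$ steps, it would accept exactly when $\Pi(D,n)$ fails, that is, exactly when it does not accept.
So it takes more than $2^n$ steps.
Since $k>1$, producing $I_n$ accounts for only $o(2^n)$ of them.
Hence $M$ takes $\Omega(2^n)$ steps on $I_n$, for all large $n$.

Given a large $m$, choose the largest $n$ with $2^{n/k}n^{c_1}\le m$.
Then $I_n$ has size at most $m$, we have $n\le k\log m$, and $2^{n+1}>m^k/(n+1)^{c_1k}$.
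The bound follows.
\end{proof}

We next show that the simulation problem satisfies the hypothesis with $k=2$.

\begin{proposition}
\label{prop:simulation}
From a cube program $\Pi$ of dimension $d$ one can compute, in time $2^{d/2}|\Pi|^{O(1)}$, a transition system and states $s,t$ such that $\Pi$ succeeds if and only if $s\not\preceq t$.
The system has two actions, and every state has at most two successors for each action.
\end{proposition}

\begin{proof}
Write each address as $x=yz$, where $y$ has $\lfloor d/2\rfloor$ bits and $z$ has $\lceil d/2\rceil$ bits.
The mask of a rule splits accordingly as $\delta=\delta_1\delta_2$, and its subcube as $\Gamma=\Gamma_1\times\Gamma_2$.

\medskip\noindent\textbf{Using the rules as actions.}
The system has a left part and a right part.
The states of the left part are the words $y$.
For each rule $\rho$, it has the transitions
\[
y\tr{\rho}y\oplus\delta_1\qquad\text{for }y\in\Gamma_1 .
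\]
The states of the right part are the pairs $(q,z)$, where $q$ is a label, and one further state $\infty$.
For each rule $\rho$, it has the following transitions.
\begin{itemize}\itemsep=0pt
\item
If $q$ is the head of $\rho$ and $z\in\Gamma_2$, then $(q,z)\tr{\rho}(q',z\oplus\delta_2)$ for each premise $q'$ of $\rho$.
For an axiom this gives no transition.
\item
For all other pairs, $(q,z)\tr{\rho}\infty$.
Also $\infty\tr{\rho}\infty$.
\end{itemize}
We claim that
\[
q(yz)\text{ is derivable}\quad\Longleftrightarrow\quad y\not\preceq(q,z).
\]

For the implication from left to right, use induction on the derivation, and let $\rho$ be its last rule.
Then $y\tr{\rho}y\oplus\delta_1$.
Every $\rho$-successor of $(q,z)$ has the form $(q',z\oplus\delta_2)$ for a premise $q'$.
By induction, none of them simulates $y\oplus\delta_1$.
So $y\not\preceq(q,z)$.

For the converse, let $\mathcal R$ consist of all pairs $(y,\infty)$ and all pairs $(y,(q,z))$ for which $q(yz)$ is not derivable.
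We check that $\mathcal R$ is a simulation.
Pairs of the first kind are immediate.
Take a pair of the second kind and a transition $y\tr{\rho}y\oplus\delta_1$.
If $(q,z)\tr{\rho}\infty$, we are done.
Otherwise $\rho$ has head $q$ and $yz\in\Gamma$.
Since $q(yz)$ is not derivable, $\rho$ has a premise $q'$ for which $q'(yz\oplus\delta)$ is not derivable.
The transition to $(q',z\oplus\delta_2)$ is the required answer.

For the goal $q_0(y_0z_0)$ we therefore take $s=y_0$ and $t=(q_0,z_0)$.

\medskip\noindent\textbf{Reducing to two actions.}
By repeating rules, we may assume that there are exactly $2^\lambda$ of them, with $\lambda\ge1$.
Name them by the binary words of length $\lambda$.
Replace each state $r$ by the states $(r,u)$, where $u$ is a binary word shorter than $\lambda$.
For $b\in\{0,1\}$, put $(r,u)\tr{b}(r,ub)$ if $|ub|<\lambda$.
If $|ub|=\lambda$, put $(r,u)\tr{b}(r',\epsilon)$ for every old transition $r\tr{ub}r'$, where $\epsilon$ is the empty word.

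If $\mathcal R$ is a simulation in the old system, then the pairs $((r,u),(r',u))$ with $(r,r')\in\mathcal R$ form a simulation in the new one.
Conversely, the old transitions correspond exactly to the paths of length $\lambda$ that start in states $(r,\epsilon)$.
A simulation in the new system therefore restricts to a simulation in the old one.
Hence $s\preceq t$ if and only if $(s,\epsilon)\preceq(t,\epsilon)$.

The new system has $2^{d/2}|\Pi|^{O(1)}$ states, and the transitions out of each can be listed in time $|\Pi|^{O(1)}$.
\end{proof}

Theorem~\ref{theo:diagonal} and Proposition~\ref{prop:simulation} together give our main result.

\begin{corollary}
\label{cor:main}
For every deterministic word RAM that decides the simulation problem there is a constant $c$ such that, for all large $m$, it takes at least $m^2/(\log m)^c$ steps on some input of size at most $m$.
In particular, the problem cannot be decided in time $O(m^{2-\varepsilon})$ for any $\varepsilon>0$.
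This holds even for systems with two actions and at most two successors per state and action.
\end{corollary}

Two states are \emph{simulation equivalent} if each simulates the other.

\begin{corollary}
\label{cor:equivalence}
The same lower bound holds for deciding simulation equivalence.
\end{corollary}

\begin{proof}
Add two states $s^*$ and $t^*$, with the transitions $s^*\tr{0}s$, $s^*\tr{0}t$ and $t^*\tr{0}t$.
Then $t^*\preceq s^*$ always holds, and $s^*\preceq t^*$ holds if and only if $s\preceq t$.
\end{proof}

Simulation equivalence is thus provably harder than bisimilarity, by an almost linear factor.

\section{Translating the lower bound to tree automata and the $\mu$-calculus}
\label{sec:translate}

A \emph{tree automaton} over a ranked alphabet has finitely many states, a root state, and transitions $r\tr{a}(r_1,\dots,r_h)$, where the symbol $a$ has arity $h$.
It accepts a finite tree if states can be assigned to the vertices so that the root gets the root state and every vertex matches a transition.
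It is \emph{top-down deterministic} if $r$ and $a$ determine the transition.
It is \emph{bottom-up deterministic} if $a$ and $r_1,\dots,r_h$ do.
We consider arities at most two.

Given $k$ automata of total size $m$, one can test whether they accept a common tree in time $O(m^k)$.
One builds the product automaton and tests it for emptiness by linear-time Horn propagation~\cite{DG84}.

\begin{corollary}
\label{cor:tree}
Fix $k\ge2$.
Every deterministic word RAM that decides whether $k$ tree automata accept a common tree takes at least $m^k/(\log m)^c$ steps on some input of size at most $m$, for some constant $c$ and all large $m$.
This holds even for automata that are both top-down and bottom-up deterministic.
\end{corollary}

\begin{proof}
Given a cube program, cut its addresses into $k$ blocks of at most $\lceil d/k\rceil$ bits.
Masks and subcubes split as $\delta=\delta_1\cdots\delta_k$ and $\Gamma=\Gamma_1\times\dots\times\Gamma_k$.
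The alphabet is the set of rules, and the arity of a rule is its number of premises.

The states of the $i$-th automaton are the pairs $(q,y)$, where $q$ is a label and $y$ is a value of block $i$.
Its root state consists of the label of the goal and block $i$ of the address of the goal.
For each rule $\rho$ with head $q$ and each $y\in\Gamma_i$, it has the transition
\[
(q,y)\tr{\rho}\big((q',y\oplus\delta_i),\,(q'',y\oplus\delta_i)\big)
\]
if $\rho$ has premises $q',q''$, and the transition $(q,y)\tr{\rho}()$ if $\rho$ is an axiom.
This automaton is deterministic in both directions, since $y\mapsto y\oplus\delta_i$ is injective and the subcube of an axiom is a single point.

Suppose that all $k$ automata accept a tree.
At each vertex their states have the same label, and their blocks concatenate to an address.
This assigns a fact to each vertex, with the goal at the root.
The $k$ transitions at a vertex say precisely that its fact follows from those of its children by the rule written there.
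So the tree is a derivation of the goal.
Conversely, cutting the addresses of any such derivation into blocks gives $k$ accepting runs.

The automata are built in time $2^{d/k}|\Pi|^{O(1)}$, and Theorem~\ref{theo:diagonal} applies.
\end{proof}

A \emph{modal equation system} is a list of equations $Z_i=\varphi_i$.
Each $\varphi_i$ is built from the variables $Z_j$, true, false, $\wedge$, $\vee$, and the modalities $\langle a\rangle$ and $[a]$.
On a transition system, the variables denote the least sets of states that satisfy the equations.
Such systems form the simplest case of the alternation-free $\mu$-calculus in equational form.
Cleaveland and Steffen evaluate them in time proportional to the product of the sizes of the equations and the transition system~\cite{CS93}.

\begin{corollary}
\label{cor:mu}
The lower bound of Corollary~\ref{cor:main} holds for deciding whether a state satisfies a variable of a modal equation system, where $m$ is the combined size of the input.
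\end{corollary}

\begin{proof}
As the transition system, take the left part from Proposition~\ref{prop:simulation}, in its version with two actions.
For a rule $\rho$ named by the word $b_1\cdots b_\lambda$, write $\langle\rho\rangle$ for $\langle b_1\rangle\cdots\langle b_\lambda\rangle$.
Take the equations
\[
Z_{q,z}\ =\ \bigvee_{\rho}\ \langle\rho\rangle\bigwedge_{q'}Z_{q',\,z\oplus\delta_2},
\]
where $\rho$ ranges over the rules with head $q$ and $z\in\Gamma_2$, and $q'$ ranges over the premises of $\rho$.
At the states $(y,\epsilon)$ these equations restate the rules of the cube program.
Hence $(y,\epsilon)$ satisfies $Z_{q,z}$ if and only if $q(yz)$ is derivable.
Now apply Theorem~\ref{theo:diagonal} with $k=2$.
\end{proof}

\section{Concluding remarks}
\label{sec:conclusion}

We have determined the exponent of three basic problems on the deterministic word RAM.
It is $2$ for the simulation problem, $2$ for the evaluation of modal equation systems, and $k$ for the intersection of $k$ tree automata.
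All three bounds come from one encoding, which describes $T$ steps of a RAM with addresses of $\log T+O(\log\log T)$ bits.

The method has limits.
It leaves a polylogarithmic gap, with an exponent that may depend on the machine.
It gives no lower bound for randomised or non-uniform algorithms, because the diagonal machine must be deterministic and must have a finite text.
It also needs the choice between two premises in the right part of the system.
For deterministic transition systems the simulation problem lies in NL, and an unconditional quadratic lower bound remains open.

\end{document}
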